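# THE INDEX OF A PRODUCT OF FREE INVOLUTIONS

Claude

*Autonomous unpublished manuscript*

**1. Introduction.** Let $G=\mathbf Z/2$, with generator $\tau$. A *free complex* is a finite CW-complex whose cells are freely permuted by $G$. The *index* $\operatorname{ind}X$ is the least $n$ for which there is an equivariant map from $X$ to the antipodal sphere $S^n$. For the diagonal action on a product, the two projections give

$$\operatorname{ind}(X\times Y)\le \min(\operatorname{ind}X,\operatorname{ind}Y).$$

The *topological Hedetniemi conjecture* asserts that equality always holds. It comes from the work of Matsushita [13] and Wrochna [19], who deduced it from Hedetniemi's conjecture on the chromatic number of a product of graphs. Shitov [17] disproved the conjecture for graphs, but the topological statement has, to our knowledge, remained open.[^1] We show that it is false, and that the two sides need not even have the same order of magnitude.

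[^1]: Equality is known when the product has index at most 1 [19], when one factor is a sphere, and for the cohomological version of the index [6]. Bui and Daneshpajouh [5] disproved the analogous statement for finite groups other than cyclic $p$-groups and generalized quaternion 2-groups. Raanes' recent counterexamples to the weak Hedetniemi conjecture [16] use the groups $\mathbf Z/2p$. These groups have several subgroups of prime order, whereas $\mathbf Z/2$ has only one.

**2.** One factor of our examples is explicit. If $Y$ is a free $G$-space, put

$$Y'=(Y\times Y\times S^1)\big/\big((y_1,y_2,z)\sim(y_2,y_1,-z)\big),$$

with the free action $\tau[y_1,y_2,z]=[\tau y_1,\tau y_2,z]$. Start from the antipodal circle $Y_1=S^1$ and set $Y_{k+1}=Y_k'$. Then $Y_k$ is a closed flat manifold of dimension $2^k-1$.

**3. THEOREM.** *There are constants $\theta<1$ and $C$ with the following property. For all $k\geq 1$ and all $N$ there is a free complex $X$ such that*

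$$\operatorname{ind}X\ge N,\qquad \operatorname{ind}Y_k=2^k-1,\qquad \operatorname{ind}(X\times Y_k)\le C\,2^{\theta k}.$$

**APPLICATIONS.** The theorem excludes every inequality of the form $\operatorname{ind}(X\times Y)\ge\varepsilon\min(\operatorname{ind}X,\operatorname{ind}Y)$ with $\varepsilon>0$. The method also treats the groups left open in [5], so that the conjecture fails for every nontrivial finite group (§ 15).

The idea comes from Karoubi's descent theorem [9]. Its proof rests on the nilpotence of the Euler class of the sign representation in a periodic theory, which allows a sphere of small dimension to replace the universal free $G$-space. Nothing of the kind happens in mod 2 cohomology, and we exploit the difference. The index of $Y_k$ is detected by cohomology, while nilpotence (§ 10) makes $Y_k$ look small to K-theory. The index of $X$ is detected by K-theory, and multiplication by $X$ removes the obstructions which K-theory does not see.[^2]

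[^2]: We take $X$ inside a function space, in analogy with the exponential graphs of El-Zahar and Sauer [7]. For K-theoretic lower bounds on the index, see Stolz [18]. The use of K-acyclic spaces to separate cohomological from geometric invariants is familiar from the work of Taylor and of Dranishnikov in dimension theory.

**4.** We first fix some terminology. Let $M$ be a mod 2 Moore space of large dimension, and let $v:\Sigma^8M\to M$ be the Adams map, which is an isomorphism in K-theory [1]. The *periodic homotopy groups* of a pointed space $X$ are the groups $v^{-1}\pi_*\operatorname{Map}_*(M,X)$.

A finite spectrum $A$ is *negligible* if its homology groups are finite 2-groups and $K_*(A)=0$. A finite pointed complex is negligible if its suspension spectrum is. The cofibre of $v$ is an example. Negligible spectra are closed under cofibres and under smash products with finite spectra. If $A$ is negligible, then $v\wedge A$ is stably nilpotent [8].

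A $G$-space of CW homotopy type is *good* if it is connected, its homotopy groups are finite 2-groups, and its periodic homotopy groups vanish. The action need not be free. A point is good, and so is a product of two good spaces.

We use the following three results.

(A) If $\pi$ is a finite 2-group, the ring homomorphism $R(\pi)\to K^0(B\pi)$ is injective (Atiyah [3]).

(B) A simply connected space with 2-primary torsion homotopy groups and vanishing periodic homotopy groups is K-acyclic. This is due to Bousfield [4]; for this form, see [12], Proposition 2.11 and the remark following it.

(C) Let $S^0\to L$ be the finite localization of the sphere spectrum away from the negligible spectra [14]. Its fibre is a filtered colimit of negligible spectra. Then 2 acts invertibly on the Tate spectrum $L^{tG}$ of the trivial action (Kuhn [11]).

**5. PROPOSITION.** *If $X$ is good, there are free complexes of arbitrarily large index which map equivariantly to $X$.*

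*Proof.* Let $B=EG\times_GX$. Its fundamental group $\pi$ is a finite 2-group mapping onto $G$. The homotopy fibre of $B\to B\pi$ is the universal cover of $X$, which is K-acyclic by (B). Hence $K^0(B)\cong K^0(B\pi)$.

Let $\ell$ be the complex sign representation of $G$, and put $x=1-\ell$. As a character of $\pi$, the element $x$ takes the value 2. It is therefore not nilpotent in $R(\pi)$ and, by (A), not nilpotent in $K^0(B)$.

We may assume that $B$ has finite skeleta $B^{(m)}$. Since $B$ is rationally acyclic, the maps $K^{-1}(B^{(m+1)})\to K^{-1}(B^{(m)})$ have finite image. There is thus no $\lim^1$ term, and each power $x^r$ is nonzero on some skeleton. The double cover of this skeleton is a free complex which maps equivariantly to $X$. Its index is at least $2r$, because $x^r$ is the Euler class of $r\ell$ and vanishes on $RP^{2r-1}$. ∎

**6. PROPOSITION.** *Let $Y$ be a free complex and $Z$ an invariant subcomplex with $Y/Z$ negligible. Suppose that there is an equivariant map $f:Z\to S^{n-1}$. Then there are a good space $X$ and an equivariant map $X\times Y\to S^{n+1}$.*

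*Proof.* Regard $S^{n+1}$ as the unit sphere of $\mathbf R^n\oplus\mathbf R^2$. Let $\mathcal X$ be the space of all continuous maps $\varphi:Y\to S^{n+1}$ which extend $f$, with the action $(\tau\varphi)(y)=-\varphi(\tau y)$. The evaluation map $\mathcal X\times Y\to S^{n+1}$ is equivariant.

Extend $f$ to an equivariant map $\tilde f$ from $Y$ to the unit ball of $\mathbf R^n$. For $u\in S^1$, put

$$\varphi_u(y)=\Big(\tilde f(y),\ \sqrt{1-|\tilde f(y)|^2}\;u\Big).$$

Then $\tau\varphi_u=\varphi_{-u}$. The path component $X$ of $\mathcal X$ which contains all the $\varphi_u$ is therefore invariant.

The space $\mathcal X$ is the fibre over $f$ of the restriction fibration

$$\operatorname{Map}(Y,S^{n+1})\longrightarrow\operatorname{Map}(Z,S^{n+1}).$$

Since $\varphi_u$ takes its values in a disc, it is null-homotopic. Transport along a null-homotopy identifies $X$, non-equivariantly, with the component of the constant map in $\operatorname{Map}_*(A,S^{n+1})$, where $A=Y/Z$.

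For $i\geq1$, the group $\pi_iX=[\Sigma^iA,S^{n+1}]$ has a finite filtration by subquotients of the groups $\tilde H^j(\Sigma^iA;\pi_jS^{n+1})$. It is therefore a finite 2-group. Moreover,

$$\pi_i\operatorname{Map}_*(M,X)=[\Sigma^iM\wedge A,S^{n+1}].$$

Some power of $v\wedge A$ is null after finitely many suspensions, so it acts as zero on these groups for large $i$. Hence the periodic homotopy groups of $X$ vanish, and $X$ is good. ∎

**7. Euler classes.** Spectra with $G$-action are understood in the Borel sense. For a $G$-space $D$, let

$$e(D):S^0\longrightarrow E(D)$$

be the map to the cofibre of $\Sigma^\infty D_+\to S^0$. For a join, we have $E(D*D')=E(D)\wedge E(D')$ and $e(D*D')=e(D)\wedge e(D')$. For $D=S^{n-1}$, we obtain the usual class $a^n:S^0\to S^{n\sigma}$, where $\sigma$ is the real sign representation.

A *class* on a free complex $Y$ with values in $E$ is a homotopy class of equivariant maps $\Sigma^\infty Y_+\to E$. An equivariant map $S^0\to E$ defines a class on every $Y$. A class has *filtration $\geq s$* if it vanishes on the $(s-1)$-skeleton. We use the following standard facts.

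(a) Filtrations add under products.

(b) If $E$ is $(s-1)$-connected, every class with values in $E$ has filtration $\geq s$.

(c) If the class of a map $S^0\to E$ vanishes on $S^{s-1}$, it has filtration $\geq s$ on every free complex.

(d) If there is an equivariant map $Y\to D$, then $e(D)$ vanishes on $Y$. The converse holds when $D$ is $r$-connected and $\dim Y\le 2r+1$ (cf. [10]).

For the converse in (d), let $SD$ be the unreduced suspension of $D$, based at one of its poles. A null-homotopy of $e(D)$ on $Y$ is an equivariant map from $Y$ to the space of paths joining the two poles in $\Omega^\infty\Sigma^\infty SD$. By Freudenthal's theorem, the natural equivariant map from $D$ to this path space is $(2r+1)$-connected. One can therefore lift the free cells of $Y$ one orbit at a time.

**8. The role of Stiefel manifolds.** Let $q:A\to S^0$ be a map from a negligible spectrum, and let $j:S^0\to T$ be the map to its cofibre. We give $A$ and $T$ the trivial action. Choose $t$ so large that $\Sigma^tq$ comes from a map of finite pointed complexes $q':A'\to S^t$.

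**LEMMA.** *For $n\ge t+2$, there is a connected free complex $D_n\supset S^{n-1}$ such that:*

1. *$D_n/S^{n-1}$ is negligible;*
2. *there is an equivariant map $E(D_n)\to S^{n\sigma}\wedge T$ which carries $e(D_n)$ to $a^n\wedge j$ and whose fibre is $(2n-2t-1)$-connected.*

*Proof.* Let $F$ be the Stiefel manifold of orthonormal frames $f=(f_0,\dots,f_t)$ in $\mathbf R^n$, with the involution $f\mapsto -f$. It is $(n-t-2)$-connected. Let $f^\perp$ be the orthogonal complement of the frame $f$. Stereographic projection from $f_0$ identifies $S^{n-1}$ with $S^t\wedge S^{f^\perp}$, the factor $S^t$ being given by $f_1,\dots,f_t$.

Let $P\to F$ be the bundle with fibre $A'\wedge S^{f^\perp}$. The involution of $P$ covers that of $F$, is trivial on $A'$, and is $-1$ on $f^\perp$. The maps $q'\wedge 1$ define an equivariant map $P\to F\times S^{n-1}$ over $F$. We take for $D_n$ the double mapping cylinder of

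$$S^{n-1}\longleftarrow P\longrightarrow F.$$

It is connected and, up to equivariant homotopy equivalence relative to $S^{n-1}$, it is a free complex.

Let $Q$ and $Q_0$ be the fibres of the maps of suspension spectra $P_+\to F_+$ and $(F\times S^{n-1})_+\to F_+$. Both bundles have a section at infinity. Writing $\mathrm{Th}$ for the Thom space of the bundle $f^\perp$, we therefore have $Q=A'\wedge \mathrm{Th}$ and $Q_0=S^t\wedge \mathrm{Th}$. Thus $Q=Q_0\wedge A$, and the map $Q\to Q_0$ is $1\wedge q$. In particular, $D_n/S^{n-1}\simeq\Sigma Q$ is stably negligible, which proves 1.

On the other hand, $Q_0=F_+\wedge\Sigma^{-1}S^{n\sigma}$. The pushout defining $D_n$ then shows that $E(D_n)$ is the cofibre of the composite

$$F_+\wedge S^{n\sigma}\wedge A\longrightarrow S^{n\sigma}\wedge A\xrightarrow{\ 1\wedge q\ } S^{n\sigma},$$

and that $e(D_n)$ is the image of $a^n$. The cofibre of the second arrow is $S^{n\sigma}\wedge T$. We obtain the required map, and its fibre is the cofibre $E(F)\wedge S^{n\sigma}\wedge A$ of the first arrow. The three factors have cells in dimensions at least $n-t$, $n$ and $-t$ respectively. This proves 2. ∎

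**9.** *Example.* We can already disprove the conjecture. Take for $A$ the cofibre of $v$, shifted so that its top cell has dimension 0, and for $q$ the projection onto that cell. Then $q$ is onto in mod 2 homology, so $j$ is zero in mod 2 cohomology. By the Künneth formula, $a^n\wedge j$ is zero in Borel cohomology $H^*_G$ with coefficients in $\mathbf F_2$.

By part 2 of the lemma, the first map in the exact sequence

$$\tilde H^r_G(E(D_n))\longrightarrow H^r(BG)\longrightarrow H^r(D_n/G)$$

vanishes for $r<2n-2t$. If $w$ generates $H^1(BG)$, then $w^{2n-2t-1}$ is nonzero on $D_n/G$. Hence $\operatorname{ind}D_n\ge 2n-2t-1$. But §§ 5 and 6 provide free complexes $X$ of arbitrarily large index with

$$\operatorname{ind}(X\times D_n)\le n+1.$$

This is a counterexample as soon as $n>2t+2$. The ratio of the two bounds tends to 2. To make it unbounded, we need nilpotence.

**10. PROPOSITION.** *Let $i:S^0\to S^0/4$ be the inclusion of the bottom cell of the mod 4 Moore spectrum. There are an integer $m\geq1$ and a connected free complex $D\supset S^{m-1}$ such that $D/S^{m-1}$ is negligible and $i\wedge e(D)$ has filtration $\ge m+1$ on every free complex.*

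*Proof.* Put $R=S^0/4\wedge L$. By (C), the spectrum

$$R^{tG}=\operatorname*{colim}_u\,(S^{u\sigma}\wedge R)^{hG}$$

is zero. The Euler class is therefore nilpotent with these coefficients: for some $u$, the equivariant map $S^0\to S^{u\sigma}\wedge R$ defined by $a^u$, by $i$ and by the unit of $L$ is null.

Restrict this class to the finite complex $S^u$. The spectrum $L$ is a filtered colimit of cofibres $T$ of maps from negligible spectra to $S^0$. For one such $j:S^0\to T$, the class $a^u\wedge i\wedge j$ already vanishes on $S^u$. By (c), it has filtration $\geq u+1$ on every free complex.

Apply § 8 to this $T$. Choose $m\geq\max(u,\,2t+2)$ and put $D=D_m$. By (a) and (b), the class $a^m\wedge i\wedge j$ has filtration at least $(u+1)+(m-u)$, so it vanishes on $S^m$. The fibre of

$$S^0/4\wedge E(D)\longrightarrow S^0/4\wedge S^{m\sigma}\wedge T$$

is $(2m-2t-1)$-connected, and $m<2m-2t$. Hence this map is injective on classes over $S^m$. It follows that $i\wedge e(D)$ vanishes on $S^m$, and we conclude by (c). ∎

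**11. LEMMA.** *(i) We have $\operatorname{ind}Y_k=2^k-1$.*

*(ii) For every $c\geq1$, the class $4a^c$ vanishes on $(S^{c-1})'$.*

*Proof.* (i) Consider the equivariant map $g:(S^n)'\to S^{2n+1}\subset\mathbf C^{n+1}$ given by

$$g[y_1,y_2,z]=s+zd,\qquad s=\tfrac12(y_1+y_2),\quad d=\tfrac12(y_1-y_2).$$

The real vectors $s$ and $d$ are orthogonal and $|s|^2+|d|^2=1$, so $g$ does take values in the sphere.

Let $\zeta\in S^{2n+1}$ have nonzero imaginary part. If $\zeta=s+zd$, then $d$ is parallel to $\operatorname{Im}\zeta$, and $s$ is the component of $\operatorname{Re}\zeta$ orthogonal to $\operatorname{Im}\zeta$. The equation $zd=\zeta-s$ then determines $(z,d)$ up to a common sign. Thus $\zeta$ has exactly one preimage, and $g$ has degree one mod 2.

Suppose that $Y$ is a closed $n$-manifold with an equivariant map $h:Y\to S^n$ of degree one mod 2. The induced map $h':Y'\to(S^n)'$ is covered by $h\times h\times1$, so it also has degree one mod 2, and so does $gh'$. By induction, there is an equivariant map $Y_k\to S^{2^k-1}$ of degree one mod 2. It shows that $\operatorname{ind}Y_k\leq 2^k-1$. It also shows that $w^{2^k-1}\neq0$ on $Y_k/G$, which gives the opposite inequality.

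(ii) Let $\rho:S^{c-1}\times S^{c-1}\times S^1\to(S^{c-1})'$ be the double covering. Its source maps equivariantly to $S^{c-1}$, so $\rho^*a^c=0$. Applying the transfer gives $\rho_!(1)\cdot a^c=0$.

The covering $\rho$ is pulled back from the double covering of the circle. Hence $\rho_!(1)$ comes from an element of degree 2 in the stable cohomotopy group $\pi^0(S^1_+)=\mathbf Z\oplus\mathbf Z/2$. Consequently $2\rho_!(1)=4$, and $4a^c=0$. ∎

**12. Proof of Theorem 3.** For a free complex $Y$, let $\kappa(Y)$ be the least integer $c\geq1$ for which there are a good space $X$ and an equivariant map $X\times Y\to S^{c-1}$. With $m$ as in § 10, put

$$\lambda=2-\frac1{m+1}.$$

We shall prove that

$$\kappa(Y')\le\lambda\,\kappa(Y)+m+2.\tag{$*$}$$

Let $c=\kappa(Y)$ and $V=(S^{c-1})'$, a manifold of dimension $2c-1$. Let $r$ be the least integer with $r(m+1)>c$, and consider the join

$$J=S^{c-1}*D*\dots*D\qquad(r\text{ copies of }D).$$

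Its Euler class is $a^c\wedge e(D)^{\wedge r}$. We first show that this class vanishes on $V$.

By § 11 (ii), the class $a^c$ on $V$ is the Bockstein image of a class $y$ with values in $\Sigma^{-1}(S^0/4)\wedge S^{c\sigma}$. By (b), $y$ has filtration $\geq c-1$.

The identity of $S^0/4$ has order 4 [2]. There is therefore a map $\mu:S^0/4\wedge S^0/4\to S^0/4$ with $\mu(1\wedge i)=1$. For any class $b$ with values in a spectrum of the form $S^0/4\wedge E$, we then have

$$b\wedge e(D)=\mu\big(b\wedge(i\wedge e(D))\big).$$

By § 10 and (a), multiplication by $e(D)$ raises the filtration of such a class by at least $m+1$. The filtration of $y\wedge e(D)^{\wedge r}$ is thus at least

$$c-1+r(m+1)>2c-1=\dim V.$$

So this class is zero on $V$, and so is its Bockstein image $e(J)$.

Since $D$ is connected and $r\geq1$, the join $J$ is $c$-connected. By (d), there is an equivariant map $V\to J$.

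The complex $J$ contains the sphere

$$S^{c-1}*S^{m-1}*\dots*S^{m-1}=S^{c+rm-1}.$$

The quotient is negligible. Indeed, up to suspension it is the cofibre of the smash product of the identity of $S^{c\sigma}$ with $r$ maps $S^{m\sigma}\to E(D)$, each of which has negligible cofibre. By § 6, there are a good space $X_2$ and an equivariant map $X_2\times J\to S^{c+rm+1}$.

Finally, choose a good space $X_1$ and an equivariant map $\psi:X_1\times Y\to S^{c-1}$. The formula

$$(x,[y_1,y_2,z])\longmapsto[\psi(x,y_1),\psi(x,y_2),z]$$

defines an equivariant map $X_1\times Y'\to V$. By composition, we obtain

$$X_2\times X_1\times Y'\longrightarrow X_2\times V\longrightarrow X_2\times J\longrightarrow S^{c+rm+1}.$$

The space $X_2\times X_1$ is good, so $\kappa(Y')\le c+rm+2$. Since $r\le c/(m+1)+1$, this proves $(*)$.

Now $\kappa(Y_1)\le2$ and $1<\lambda<2$. Hence $(*)$ gives $\kappa(Y_k)\le C\lambda^k$ for some constant $C$. Put $\theta=\log_2\lambda$. By § 5, the good space in the definition of $\kappa(Y_k)$ receives equivariant maps from free complexes $X$ of arbitrarily large index. For these, $\operatorname{ind}(X\times Y_k)\le C2^{\theta k}$. Together with § 11 (i), this proves the theorem. ∎

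**13.** *Remark.* We have not tried to optimize $\theta$. We do not know whether $\operatorname{ind}(X\times Y)$ can stay bounded while the indices of both factors tend to infinity. The iteration in § 12 is limited by the stable range in (d).

**14. Generalization.** Let $G$ now be a nontrivial cyclic $p$-group or a generalized quaternion 2-group. Define $\operatorname{ind}X$ as the least $n$ for which $X$ maps equivariantly to $E_nG$, the join of $n+1$ copies of $G$. The group $G$ has a unitary representation $U$, of real dimension $d$ say, with a free action on the unit sphere $S(U)$. In § 4 and in (A) and (B), replace the prime 2 by $p$, using the Adams map at $p$. The argument of § 9 then goes through with four changes.

1. In § 5, take for $x$ the K-theory Euler class of $U$. Its character $g\mapsto\det(1-g)$ is nonzero at every $g\ne1$, so $x$ is not nilpotent in $R(\pi)$. The class $x^r$ vanishes on $E_sG/G$ for $s<rd$, because $E_sG$ then maps equivariantly to $S(rU)$.

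2. In § 6, replace $\mathbf R^n$ by $W=nU$ and $\mathbf R^2$ by $U$. We have $g\varphi_u=\varphi_{gu}$, and $S(U)$ is connected. We obtain a good space $X$ and an equivariant map $X\times Y\to S(W\oplus U)$.

3. In § 8, use real orthonormal frames in $W$. The group acts freely on their Stiefel manifold. We obtain a free complex $D\supset S(W)$ with negligible quotient, and a map $E(D)\to S^W\wedge T$ with $(2nd-2t-1)$-connected fibre.

4. In § 9, use $\mathbf F_p$-coefficients and replace $w$ by the Euler class of $U$. By the Gysin sequence, this class is not nilpotent in $H^*(BG;\mathbf F_p)$. Its powers of degree less than $2nd-2t$ are nonzero on $D/G$.

We have thus proved the following theorem.

**15. THEOREM.** *Let $G$ be a nontrivial cyclic $p$-group or a generalized quaternion 2-group. There are constants $d$ and $t$ such that, for all large $n$ and all $N$, there are finite free $G$-complexes $X$ and $D$ with*

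$$\operatorname{ind}X\ge N,\qquad\operatorname{ind}D\ge(2n-1)d-2t,\qquad\operatorname{ind}(X\times D)<(n+1)d.$$

Bui and Daneshpajouh [5] have given counterexamples for all the other nontrivial finite groups. The topological Hedetniemi conjecture therefore holds for no nontrivial finite group.
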